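\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\AGL}{AGL}
\newcommand{\F}{\mathbb{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Multiply transitive groups without the Classification]{An absolute bound on multiple transitivity without the Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

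\begin{abstract}
A permutation group is \emph{$t$-transitive} if it is transitive on $t$-tuples of distinct points. The problem of bounding $t$ for finite groups that do not contain the alternating group goes back to Jordan. The Classification of Finite Simple Groups gives $t\le 5$, but the bounds known without it grow with the degree. We prove, without using the Classification, that every finite $(2\cdot 31^4)$-transitive group is alternating or symmetric. The proof is a study of fusion at the prime $31$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a permutation group on a set $\Omega$ of finite size $n$, and let $t\le n$. Then $G$ is \emph{$t$-transitive} if it is transitive on the $t$-tuples of distinct points of $\Omega$. We call $G$ a \emph{giant} if it contains $\Alt(\Omega)$.

Two questions about primitive groups other than giants have been studied since the 19th century: how large can they be, and how highly transitive? The first is usually approached through the minimal base size $b(G)$, as in the work of Bochert \cite{Bo}, Babai \cite{Ba} and Pyber \cite{Py}. With the Classification of Finite Simple Groups (CFSG), Liebeck \cite{Li} showed that $b(G)=O(\log n)$ outside an explicit family, and Moscatiello and Roney-Dougal \cite{MRD} obtained the sharp bound $\lceil\log_2 n\rceil+1$, with one further exception.

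This paper concerns the second question. A $t$-transitive group that is not a giant satisfies $t\le b(G)$. However, $\AGL_d(2)$ has base size $\log_2n+1$, so general bounds on base size cannot take us below a logarithm. Jordan \cite{Jo} proved that $t=O(\log^2n/\log\log n)$; see \cite{BS} for a short proof. In 1934 Wielandt \cite{W34} improved this to $t=O(\log n)$, which as far as we know is still the best published bound that does not depend on CFSG. Later Wielandt \cite{W60} showed that $t\le7$ if the outer automorphism group of every finite simple group is soluble, and Nagao \cite{Na} and O'Nan \cite{ON} reduced this to $t\le 6$ and $t\le5$. Their hypothesis is Schreier's conjecture, which is known only as a consequence of CFSG. See \cite{Ca,DM} for the classification of multiply transitive groups that CFSG provides.

Our main result removes the dependence on $n$.

\begin{mainthm}\label{thm:main}
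Let $t=2\cdot31^4$. Then every finite $t$-transitive permutation group is a giant. The proof uses neither CFSG nor Schreier's conjecture.
\end{mainthm}

We have not tried to optimise the constant. The following consequence is also independent of CFSG.

\begin{maincor}\label{cor:main}
Let $t=2\cdot31^4$ and $n\ge2t$. Every subgroup of $\Sym(n)$ that is transitive on $t$-subsets is a giant, and every maximal subgroup of $\Sym(n)$ other than $\Alt(n)$ is the automorphism group of a $t$-uniform hypergraph.
\end{maincor}

We deduce Theorem~\ref{thm:main} from a statement about fusion in an arbitrary finite group. Here $J(R)$ is the subgroup of $R$ generated by its abelian subgroups of largest order. A subgroup $X\le R$ is \emph{strongly closed} with respect to $H$ if $X^h\cap R\le X$ for all $h\in H$, and is \emph{weakly closed} if it is the only $H$-conjugate of $X$ in $R$.

\begin{mainthm}\label{thm:local}
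Let $p=31$, let $R$ be a Sylow $p$-subgroup of a finite group $H$, and let $R\le N\le H$. Let $N$ act on a set $\Delta$ with $|\Delta|\equiv-1\pmod{p^2}$, inducing a giant, and let $X=R_{(\Delta)}$. Assume that
\begin{enumerate}
\item $X$ is normal in $N$, and $C_N(X)$ acts trivially on $\Delta$;
\item $X$ is strongly closed in $R$ with respect to $N_H(J(R))$, but not with respect to $H$.
\end{enumerate}
Consider the subgroups of $X$ that have an $H$-conjugate in $R$ acting nontrivially on $\Delta$. Then some such subgroup of largest order has an $H$-conjugate in $R$ with a nontrivial orbit on $\Delta$ of length at most $p^2$.
\end{mainthm}

The connection is as follows. In a minimal counterexample to Theorem~\ref{thm:main}, an argument of Witt \cite{Wi} provides a set $\Delta$ on which a giant is induced. If the corresponding group $C_N(X)$ acts nontrivially on $\Delta$, then we find a $p$-cycle in $G$. Otherwise Theorem~\ref{thm:local} provides an extremal subgroup of $X$ with a short orbit. A slightly larger subgroup of $X$ still has a short orbit, and high transitivity lets us move that orbit into $\Delta$, contradicting extremality.

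The use of Sylow subgroups of point stabilisers in this problem is classical: see, for example, \cite{Na,Ban,Mi}. What we add is the extremal argument just described, and Theorem~\ref{thm:local}. The substantial results that we quote are Glauberman's $ZJ$-theorem, Thompson's theorem on quadratic pairs, and the local $C(G,T)$-theorem in the form due to Bundy, Hebbinghaus and Stellmacher. They are stated in Section~\ref{sec:tools}, and none of them assumes CFSG. Section~\ref{sec:alt} deals with extensions of alternating groups, and Theorems~\ref{thm:local} and \ref{thm:main} are proved in Sections~\ref{sec:local} and \ref{sec:main}.

Throughout, groups are finite, $p=31$, and $\lambda$ is a primitive root modulo $p$. We write $G_\Delta$ and $G_{(\Delta)}$ for setwise and pointwise stabilisers, and $G^\Delta$ for the induced group. Modules are finite right modules over $\F_p$. We use \cite{Go} for standard group theory, and \cite{GLS} for standard properties of the alternating groups and groups of Lie type.

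\section{Tools from local analysis}\label{sec:tools}

If a $p$-element $x$ acts on a module $U$, then $d(x,U)$ denotes the least $d$ with $U(x-1)^d=0$. If $x$ and $y$ commute, then
\begin{equation}\label{eq:deg}
d(x^{-1}y,U)\le d(x,U)+d(y,U)-1.
\end{equation}
If $x$ permutes the summands of a direct decomposition of $U$ nontrivially, then $d(x,U)\ge p$. We regard a group $V$ of exponent $p$ and class at most $2$ as a module for its automorphism group, with addition $v+w=vw[w,v]^{1/2}$.

A group $P$ has \emph{characteristic $p$} if $C_P(O_p(P))\le O_p(P)$. Every $p$-group $E$ has a \emph{critical subgroup}: a characteristic subgroup $C$ such that $[C,E]\le Z(C)=C_E(C)$, and such that no nontrivial $p'$-automorphism of $E$ centralises $C$.

A $p$-subgroup $E$ of $H$ is \emph{centric} if $C_H(E)$ is the direct product of $Z(E)$ and a $p'$-group. Every $p$-subgroup containing a centric subgroup is centric. For a Sylow $p$-subgroup $R$ of $H$, let $\mathcal E$ be the set of centric subgroups $E\le R$ such that $N_R(E)$ is a Sylow subgroup of $N_H(E)$.

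\begin{thm}[Alperin; see {\cite[Theorem I.3.5]{AKO}}]\label{thm:alperin}
If $A$ and $A^g$ lie in $R$, then the conjugation map $A\to A^g$ is a composite of restrictions of automorphisms of groups $E\in\mathcal E$ induced by $N_H(E)$.
\end{thm}

Since $p$ is not a Fermat prime, Theorem B of Hall and Higman takes the following form.

\begin{thm}[\cite{HH}]\label{thm:HH}
Let $x$ be a $p$-element of a $p$-soluble group $\Gamma$, and let $U$ be a $\Gamma$-module with $d(x,U)<p$. Then $x$ centralises every composition factor of $U$.
\end{thm}

\begin{thm}[Glauberman, Thompson]\label{thm:ZJ}
Let $P$ have characteristic $p$ and Sylow $p$-subgroup $S$. If $Z(J(S))$ is not normal in $P$, then $P$ has a composition factor of Lie type in characteristic $p$.
\end{thm}

\begin{proof}
By the $ZJ$-theorem \cite[Theorem A]{Gl68}, the group $P$ is not $p$-stable. So there are a chief factor $U$ in $O_p(P)$ and an element $x$ with $d(x,U)=2$. Thompson's theorem states that, for $p\ge5$, a nontrivial irreducible linear group over $\F_p$ generated by elements with quadratic minimal polynomial $(x-1)^2$ is a central product of quasisimple groups of Lie type in characteristic $p$. It was announced in \cite{Th}; for published treatments see \cite{Ho,Ti}. Apply it to the normal closure of $x$, acting on an irreducible constituent of $U$.
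\end{proof}

The next result is the local $C(G,T)$-theorem, for $p\ge5$, in the special case where a Sylow subgroup lies in only one maximal subgroup.

\begin{thm}[\cite{BHS}]\label{thm:BHS}
Let $P$ have characteristic $p$ and Sylow $p$-subgroup $S$. Assume that $S$ lies in a unique maximal subgroup of $P$, and that no nontrivial characteristic subgroup of $S$ is normal in $P$. Then $O^p(P)=G_1\times\dots\times G_r$, where $S$ permutes the $G_i$ transitively, $G_i/O_p(G_i)\cong\SL_2(q)$ for a power $q$ of $p$, and $O_p(G_i)$ is the natural module $\F_q^2$.
\end{thm}

We shall need three further lemmas.

\begin{lemma}\label{lem:section}
Let $K$ be a perfect subgroup of a group $\Gamma$, and let $Y$ be a normal $p$-subgroup of $\Gamma$ with $[Y,K]\ne1$. Then $\Gamma$ has a chief factor $V/V_0$ on which $K$ acts nontrivially, such that $V\le Y$ has exponent $p$ and $V'\le V_0\le Z(V)$.
\end{lemma}

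\begin{proof}
Let $K^*$ be the normal closure of $K$, and let $V\le Y$ be minimal among the normal subgroups of $\Gamma$ that $K^*$ does not centralise. As $K^*$ is perfect, $V=[V,K^*]\le K^*$. So $V_0=C_V(K^*)$ is central in $V$, and $V/V_0$ is a chief factor on which $K$ acts nontrivially. Now $V$ has class at most $2$, so $\Omega_1(V)$ has exponent $p$. Since $p$ is odd, $K^*$ does not centralise $\Omega_1(V)$, so $V=\Omega_1(V)$.
\end{proof}

The following subgroup is a simplified form of Glauberman's $K_\infty$ \cite{Gl71}.

\begin{lemma}\label{lem:theta}
Each $p$-group $S$ has a characteristic subgroup $\Theta(S)$, containing every normal subgroup of class at most $2$, with the following property. Let $C\le E\le S$, where $C$ is normal in $S$ and has class at most $2$. If $[C,x,x,x]\ne1$ for all $x\in S\setminus E$, then $\Theta(S)=\Theta(E)$.
\end{lemma}

\begin{proof}
For $F\le S$, let $\gamma_S(F)$ be generated by the subgroups of $S$ of class at most $2$ that are normalised by $F$. The map $\gamma_S$ reverses inclusion, so $\gamma_S^2$ has a least fixed point $\Theta(S)$, and this contains $\gamma_S(S)$.

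If $B$ has class at most $2$ and is normalised by $C$, then $[C,B,B,B]=1$, so $B\le E$. Thus $\gamma_S$ and $\gamma_E$ agree on the subgroups between $C$ and $E$, and map this interval to itself. Hence $\Theta(E)$ is fixed by $\gamma_S^2$, and so $C\le\Theta(S)\le\Theta(E)$. Then $\Theta(S)$ is fixed by $\gamma_E^2$, and equality follows.
\end{proof}

Our last lemma is a variant of the replacement theorems of Thompson and Glauberman \cite[Chapter 8]{Go}.

\begin{lemma}\label{lem:replace}
Let $V_0\le V$ be normal subgroups of a $p$-group $S$, where $V$ has exponent $p$ and $V'\le V_0\le Z(V)$. If $J(S)$ does not centralise $U=V/V_0$, then $1<d(x,U)\le8$ for some $x\in S$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of abelian subgroups of $S$ of largest order. For $A\in\mathcal A$, let $I$ be the augmentation ideal of $\F_pA$. Let $v$ lie in an elementary abelian $A$-invariant subgroup of $S$, written additively, and let $M=vI$. If $v(a-1)\equiv v(b-1)$ modulo $C_M(A)$, then $a$ and $b$ agree on $M$. So $|A:C_A(M)|\le|M:C_M(A)|$. Since $M\cap A=C_M(A)$, the maximality of $|A|$ forces equality. Therefore
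\begin{equation}\label{eq:thompson}
A_v:=MC_A(M)\in\mathcal A,\quad\text{and each coset of $C_M(A)$ in $M$ contains some $v(a-1)$ with $a\in A$.}
\end{equation}

We first show that some $A\in\mathcal A$ acts nontrivially on $U$ and satisfies $V'I^2=0$. This is clear if $J(S)$ centralises $V'$. Otherwise, choose $A$ not centralising $V'$, with $|A\cap V'|$ maximal. Then $A$ acts nontrivially on $U$. If $V'I^2\ne0$, pick $v\in V'$ with $vI^2\ne0=vI^3$. The group $A_v\cap V'=vI+(A\cap V')$ is larger than $A\cap V'$. It is not equal to $V'$, since $V'I\ne V'I^2$, so $A_v$ does not centralise $V'$. This contradicts the choice of $A$.

Among all $A$ with these two properties, choose one with $|A\cap V|$ maximal. Let $\ell$ be least with $UI^\ell=0$. It suffices to show that $\ell\le8$, so suppose that $\ell\ge9$. The commutator map $f\colon U\times U\to V'$ satisfies
\[f(u(a-1),w)=f(u,w(a^{-1}-1))a+f(u,w)(a-1).\]
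As $V'I^2=0$, it follows that $f(UI^i,w)=0$ whenever $wI^{i-1}=0$. So the preimage $V_1$ of $UI^{\ell-4}$ is abelian and centralises $A\cap V$.

Choose $v\in V_1$ and $\omega\in I^2$ with $v\omega I\not\le V_0$. By \eqref{eq:thompson}, some $a\in A$ acts on $vI$ as $1+\omega$, and this $a$ acts nontrivially on $U$. Choose $w\in v\F_pA$ with $wI^2\ne0=wI^3$. Then $a$ centralises $wI$, so $a\in A_w$. Thus $A_w$ has the same two properties as $A$. However, $A_w\cap V$ contains both $A\cap V$ and $wI\not\le A$, a contradiction.
\end{proof}

\section{Extensions of alternating groups}\label{sec:alt}

In this section we show that the $p$-elements of an extension of an alternating group have large minimal polynomials. We begin with a lemma that uses the equality $p=2^5-1$.

\begin{lemma}\label{lem:kernel}
Let a group $\Gamma$ act on $k\ge p+1$ points, inducing a giant, with $p$-soluble kernel. Let $U$ be a $\Gamma$-module. If some $p$-element $x$ moves a point and satisfies $d(x,U)<p$, then $C_\Gamma(U)$ also induces a giant.
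\end{lemma}

\begin{proof}
It suffices to show that $C_\Gamma(U)$ moves a point. Since $x^p\in C_\Gamma(U)$, we may assume that $x$ induces a permutation $\bar x$ of order $p$.

There is a nontrivial $2$-subgroup $F$ of $\Alt(k)$ with $[F,\bar x]=F$. If $\bar x$ has just one $p$-cycle, take the translation subgroup of $\AGL_1(32)$, acting on this cycle and one further point. Otherwise, take the even products of the transpositions that interchange corresponding points of two $p$-cycles. The preimage of $F\langle\bar x\rangle$ is $p$-soluble. By Theorem~\ref{thm:HH}, the normal closure of $x$ in this preimage induces a $p$-group on $U$. So the image of $C_\Gamma(U)$ contains $F$.
\end{proof}

\begin{hyp}\label{hyp}
The group $N$ acts on a set $\Delta$ with $|\Delta|\equiv-1\pmod{p^2}$, inducing a giant. The subgroup $R$ is a Sylow $p$-subgroup of $N$, and $X=R_{(\Delta)}$ is normal in $N$. We write $K$ for the smallest normal subgroup of $N$ with $K^\Delta=\Alt(\Delta)$.
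\end{hyp}

The group $K$ exists and is perfect, because $\Alt(\Delta)$ is perfect. Every normal subgroup of $N$ either contains $K$ or acts trivially on $\Delta$. In particular, $C_N(X)$ acts trivially on $\Delta$ if and only if $[X,K]\ne1$. Note also that $N_{(\Delta)}/X$ is a $p'$-group, and that $R\le KX$. We assume Hypothesis~\ref{hyp} for the rest of this section.

\begin{lemma}\label{lem:large}
Let $U$ be an $N$-module on which $K$ acts nontrivially.
\begin{enumerate}
\item[(i)] If $x\in R\setminus X$, then $d(x,U)\ge p$.
\item[(ii)] Let $a,b\in R$ induce commuting permutations of $\Delta$ of order $p$. Suppose that $a$ has at least $2p$ cycles of length $p$, and that $b$ permutes these cycles nontrivially. Then $U(a-1)^{p-1}(b-1)^2\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $U$ is irreducible. Then $X\le C_N(U)\le N_{(\Delta)}$, so we may also assume that $U$ is faithful and that $N_{(\Delta)}$ is a $p'$-group. Part (i) follows from Lemma~\ref{lem:kernel}.

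Let $y\in N$ have order $p$, with $k\ge2p$ cycles of length $p$ on $\Delta$. Let $W_y\cong C_p\wr\Alt(k)$ be the evident subgroup of the centraliser of $y^\Delta$. Let $z\in C_N(y)$ have order $p$ and permute the $p$-cycles of $y$ nontrivially, and let $U_1$ be a $C_N(y)$-submodule with $d(z,U_1)<p$. We claim that every element of order $p$ in the derived group $W_y'$ is induced by an element of order $p$ in $C_N(y)$ that centralises $U_1$.

Indeed, by coprime action the preimage $\Gamma$ of $W_y\langle z^\Delta\rangle$ in $C_N(y)$ maps onto this group. By Lemma~\ref{lem:kernel}, the normal subgroup $C_\Gamma(U_1)$ induces $\Alt(k)$ on the cycles. So its image in $\Sym(\Delta)$ contains $W_y'$, and the claim follows.

Suppose that (ii) fails, and apply the claim with $(y,z,U_1)=(a,b,U(a-1)^{p-1})$. We obtain an element $c\in C_N(a)$ of order $p$ with $U(a-1)^{p-1}(c-1)=0$, which permutes $2p$ of the cycles of $a$ in two orbits and fixes all other points. Now apply the claim with $(y,z,U_1)=(c,a,U(c-1))$. Since $c$ has exactly $2p$ cycles of length $p$, we have $c^\Delta\in W_c'$. The only $p$-element of $C_N(c)$ inducing $c^\Delta$ is $c$ itself. Hence $U(c-1)^2=0$, which contradicts (i).
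\end{proof}

\begin{lemma}\label{lem:functors}
If $[X,K]\ne1$, then $J(R)=J(X)$, $\Theta(R)=\Theta(X)$ and $[\Theta(R),K]\ne1$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:section} to $X\unlhd N$. Then $X$ centralises $V/V_0$, whilst $d(x,V/V_0)\ge p$ for all $x\in R\setminus X$, by Lemma~\ref{lem:large}(i). Now use Lemma~\ref{lem:replace}, and Lemma~\ref{lem:theta} with $C=V$.
\end{proof}

The group $R^\Delta$ is a Sylow subgroup of $\Sym(\Delta)$, so it has $p-1$ fixed points and $p-1$ orbits of length $p$. Its $p$-cycles generate subgroups of order $p$ with pairwise disjoint supports $\Delta_1,\dots,\Delta_k$, and these cover the points that $R$ moves. We number them so that $\Delta_1$ is an $R$-orbit.

\begin{lemma}\label{lem:central}
Suppose that $[X,K]=1$. Then $R=X\times(R\cap K)$. Let $D_i$ be the subgroup of order $p$ in $R\cap K$ with support $\Delta_i$, and let $B=D_1\times\dots\times D_k$.
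\begin{enumerate}
\item[(i)] The $D_i$ are conjugate in $K$ and are permuted by $R$. Moreover, $C_R(B)=X\times B$ is the kernel of this permutation action.
\item[(ii)] Some $\tau_i\in K$ acts on $D_i$ as the $\lambda$th power map, and centralises $X$ and all $D_j$ with $j\ne i$.
\item[(iii)] We may choose $\tau_1$ so that $R=D_1\times C_R(\tau_1)$ and $C_R(\tau_1)=R_{(\Delta_1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $K_{(\Delta)}$ has central Sylow $p$-subgroup $K\cap X$, so it has a normal $p$-complement. The Schur multiplier of $\Alt(\Delta)$ has order $2$, and hence $K\cap X=1$. So $R=X\times(R\cap K)$, and $K$ is an extension of a $p'$-group by $\Alt(\Delta)$. Conjugacy and normalisers of $p$-subgroups therefore lift from $\Alt(\Delta)$ to $K$. Take $\tau_i$ to induce multiplication by $\lambda$ on $\Delta_i\cong\F_p$, to interchange two fixed points of $R$, and to fix all other points.
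\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

Throughout this section Hypothesis~\ref{hyp} holds, and $H$ is a group containing $N$ in which $R$ is a Sylow subgroup.

\begin{defn}
A subgroup $A\le X$ is \emph{mobile} if there exists $g\in H$ such that $A^g\le R$ and $A^g\not\le X$. We assume that mobile subgroups exist, and write $\mu$ for their largest order. A subgroup $P$ of $H$ is \emph{active} if there exist $A\le X\cap P$ of order $\mu$ and $g\in P$ such that $A^g\le R$ and $A^g\not\le X$. We say that $H$ is \emph{reduced} if $N_H(Y)$ is inactive for every nontrivial normal subgroup $Y$ of $N$ contained in $X$.
\end{defn}

Suppose that $P$ is inactive, that $g\in P$, and that $A$ and $A^g$ are subgroups of $R\cap P$ of order $\mu$. Then $A\le X$ if and only if $A^g\le X$. We shall use this repeatedly.

Until Section~\ref{subsec:end} we assume that $H$ is reduced. We first choose a minimal active subgroup, and then treat three cases in turn.

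\subsection{A minimal active subgroup}

By Theorem~\ref{thm:alperin}, there is an $E_0\in\mathcal E$ such that $N_H(E_0)$ is active. Choose $E_0$ so that $S=N_R(E_0)$ has largest order. Let $P$ be minimal among the active subgroups of $N_H(E_0)$ that contain $S$, and put
\[E=O_p(P),\qquad L=O^p(P).\]
Then $E$ contains $E_0$, and so is centric.

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item[(i)] If $P_0\unlhd P$, then $L\le P_0$ or $S\cap P_0\le E$.
\item[(ii)] $S\cap L\not\le X$ and $[E,L]\ne1$.
\item[(iii)] $O_{p',p}(P)=O_{p'}(P)\times E$, and $P/O_{p'}(P)$ has characteristic $p$.
\item[(iv)] If $S\ne R$ and $F\unlhd P$ is centric, then $S$ is a Sylow subgroup of $N_H(F)$. In particular, $N_R(E)=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $A\le X\cap S$ of order $\mu$ and $g\in P$ with $A^g\le S$ and $A^g\not\le X$.

(i) Let $S_0=S\cap P_0$. Both $AS_0$ and $AS_0^{g^{-1}}$ are Sylow subgroups of $AP_0$, so some $c\in P_0$ conjugates the second to the first. Then $A^c\le S$ and $c^{-1}g\in N_P(S_0)$. Hence $P_0S$ or $N_P(S_0)$ is active, and so equals $P$.

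(ii) We may take $g\in L$, and then $A^g\le A(S\cap L)$. This proves the first claim. If $L$ centralised the centric subgroup $E$, then $L$ would be a $p'$-group.

(iii) By (ii), $L\not\le O_{p',p}(P)$. Now use (i) and the fact that $E$ is centric.

(iv) Suppose that $S$ is properly contained in a Sylow subgroup $S_1$ of $N_H(F)$, and choose $u\in H$ with $S_1^u\le R$. Decompose the conjugation map $S\to S^u$ by Theorem~\ref{thm:alperin}. Each member of $\mathcal E$ that occurs has order at least $|S|$, so its normaliser in $R$ has order greater than $|S|$. Its normaliser in $H$ is therefore inactive. Thus $A^u\le X$ and $A^{gu}\not\le X$, so $N_H(F^u)$ is active. But $F^u\in\mathcal E$ and $N_R(F^u)=S_1^u$, contrary to the choice of $S$.
\end{proof}

The groups $P$ and $P/O_{p'}(P)$ induce the same maps between subgroups of $S$. By (iii), the same subgroups of $S$ are normal in each. From here to the end of Section~\ref{subsec:B} we therefore replace $P$ by $P/O_{p'}(P)$, so that $P$ has characteristic $p$. Let $P^\circ$ be the largest normal subgroup of $P$ with $S\cap P^\circ=E$.

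\begin{lemma}\label{lem:rankone}
Suppose that $P$ has a composition factor of Lie type in characteristic $p$. Then $LP^\circ/P^\circ$ is a direct product of copies of $\PSL_2(q)$ or of $\PSU_3(q)$, permuted transitively by $S$, where $q$ is a power of $p$. Furthermore, $S$ lies in a unique maximal subgroup of $P$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(i), $\bar L=LP^\circ/P^\circ$ is a minimal normal subgroup of $P/P^\circ$. So it is a product of simple groups of Lie type, permuted transitively by $S$. The group $P$ acts on the building of $\bar L$, and $S$ fixes a chamber $c$. For an $S$-orbit $I$ of nodes of the diagram, let $P_I$ be the stabiliser of the residue of type $I$ containing $c$.

Let $A$ and $g$ be as in the previous proof, so that $A$ fixes $c$ and $c^{g^{-1}}$. Given two distinct chambers fixed by $A$, consider the types of the first steps of minimal galleries from the first to the second. They form an $A$-invariant set. Take an $A$-orbit in this set, and project the second chamber to the residue of that type containing the first. This gives an $A$-invariant chamber which is closer to the second. So there are $A$-invariant chambers $c=c_0,\dots,c_m=c^{g^{-1}}$ such that each consecutive pair lies in a residue whose type is an $S$-orbit.

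By Sylow's theorem we may choose $g_j\in P$ with $c_j^{g_j}=c$ and $A^{g_j}\le S$, where $g_0=1$ and $g_m=g$. Each $g_j^{-1}g_{j+1}$ lies in some $P_I$. Hence some $P_I$ is active, so $P_I=P$ and $S$ is transitive on the nodes. As $p\ge5$, the stabiliser in $S$ of a simple factor fixes all of its nodes. So the factors have rank one, which proves the first claim.

A group $\PSL_2(q)$ or $\PSU_3(q)$ is generated by any two of its Sylow $p$-subgroups. So if $S\le P_1\le P$ and $P_1$ does not fix $c$, then $P=P_1P^\circ$. In that case, Sylow's theorem provides $g_1\in P_1\cap gP^\circ$ with $A^{g_1}\le S$. Since $P^\circ S$ is inactive, $A^{g_1}\not\le X$. Thus $P_1$ is active, and $P_1=P$.
\end{proof}

\subsection{The case $S\ne R$}\label{subsec:A}

Here we use the method of pushing up; compare \cite{GN,He}.

\begin{lemma}\label{lem:blocks}
Suppose that $S\ne R$, and let $Q=O_p(L)$. Then $L$ is perfect, $Q'\le Z(L)$, and $L/Q'$ is a direct product $G_1\times\dots\times G_r$ as in Theorem~\ref{thm:BHS}. In particular, $Q/Q'$ is a chief factor of $P$, and $C_S(Q/Q')=E$.
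\end{lemma}

\begin{proof}
Let $C$ be a characteristic subgroup of $S$ that is normal in $P$. We claim that $[C,L]=1$. If not, then $C_S(C)=C_E(C)$ by Lemma~\ref{lem:basic}(i). So $F=CC_S(C)$ is characteristic in $S$ and normal in $P$, and $C_S(F)\le F\le E$.

Let $S_1$ be a Sylow subgroup of $N_H(F)$ containing $S$. Then $N_{S_1}(E)=S$, by Lemma~\ref{lem:basic}(iv). The group $C_{S_1}(F)$ is normalised by $E$. If it were not contained in $E$, then it would contain an element of $N_{S_1}(E)\setminus E$, contrary to $C_S(F)\le E$. So $C_{S_1}(F)=Z(F)$, and $F$ is centric. Now $N_R(S)>S$ normalises $F$, which contradicts Lemma~\ref{lem:basic}(iv) and proves the claim.

Let $C_0$ be the product of all such subgroups $C$. No nontrivial characteristic subgroup of $S/C_0$ is normal in $P/C_0$. A $p'$-element that centralises $E/C_0$ lies in $L$, so centralises $E$, and so is trivial. Thus $P/C_0$ has characteristic $p$. By Theorem~\ref{thm:ZJ} and Lemma~\ref{lem:rankone}, we may apply Theorem~\ref{thm:BHS} to $P/C_0$.

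It follows that $L$ is perfect, and is an extension of the central subgroup $L\cap C_0$ by $G_1\times\dots\times G_r$. The Schur multiplier of $L/Q\cong\SL_2(q)^r$ is trivial, so $Q=[Q,L]$. The central involution $(-1,\dots,-1)$ of $L/Q$ inverts $Q/(L\cap C_0)$, and so splits off $(L\cap C_0)/Q'$ as a direct summand of $Q/Q'$. Hence $L\cap C_0=Q'$. The last assertion follows from Lemma~\ref{lem:basic}(i).
\end{proof}

\begin{prop}\label{prop:A}
If $S\ne R$, then some mobile subgroup of order $\mu$ has an $H$-conjugate in $R$ with a nontrivial orbit on $\Delta$ of length at most $p^2$.
\end{prop}

\begin{proof}
Retain the notation of Lemma~\ref{lem:blocks}, and let $T=S\cap L$. We choose a normal subgroup $V$ of $R$ as follows.
\begin{enumerate}
\item[(a)] If $[X,K]=1$, let $V$ be the group $B$ of Lemma~\ref{lem:central}.
\item[(b)] If $[Z(X),K]\ne1$, let $V=\Omega_1(Z(X))$.
\item[(c)] Otherwise, let $V$ be given by Lemma~\ref{lem:section}, applied to $X\unlhd N$.
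\end{enumerate}
In each case $V$ has exponent $p$ and class at most $2$. In cases (b) and (c) it is an $N$-module on which $K$ acts nontrivially. Since $N_R(E)=S$, we have the following fact:
\begin{equation}\label{eq:grow}
\text{if $E$ normalises $F\le R$, and $F\cap S\le E$, then $F\le E$.}
\end{equation}

\smallskip\noindent\emph{Step 1: $Q'$ centralises $V$.}
In case (c), the Frattini argument gives $N=KN_N(R)$. So $Z(R)\cap X$ is a nontrivial normal subgroup of $N$, and it lies in $Z(E)$. As $H$ is reduced, $L$ does not centralise it. Therefore $Z(E)\cap Q$ covers the chief factor $Q/Q'$, and so $Q'=1$.

In the other two cases $V$ is abelian. If $V\cap Q\le Q'$, then $V\cap S$ centralises $Q/Q'$, so $V\le E$ by \eqref{eq:grow}. Then $[V,Q,Q]=1$, and hence $[V,Q']=1$. If instead $V\cap Q\not\le Q'$, let $Z=[V\cap Q,Q]\le V\cap Q'$. This is normal in $P$, and the centre of $Q/Z$ covers $Q/Q'$. So $Q'=Z\le V$, and again $[V,Q']=1$.

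\smallskip
Thus $Q$ induces an elementary abelian group on $V$. Call $a\in Q$ \emph{generic} if none of its $r$ components in $Q/Q'\cong(\F_q^2)^r$ is fixed by $T$. The generic elements generate $Q$ modulo $Q'$.

\smallskip\noindent\emph{Step 2: if $a$ is generic and $b\in Q$, then $V(a-1)^{p-1}(b-1)^2=0$.}
An element $x\in S\setminus TE$ either permutes the summands $\F_q^2$ nontrivially, or acts on one of them semilinearly with a nontrivial field automorphism. In both cases $d(x,Q/Q')\ge p$. On the other hand, $V\cap S$ is normal in $S$ and has class at most $2$, so its elements $x$ satisfy $d(x,Q/Q')\le3$. Hence $V\cap S\le TE$.

The centraliser of $aQ'$ in $TE$ is $E$, so $C_V(a)\cap S\le E$. Since $[E,a]\le Q'$, Step 1 shows that $E$ normalises $C_V(a)$. So $C_V(a)\le E$ by \eqref{eq:grow}, and therefore $[C_V(a),Q]\le V\cap Q'\le Z(V)\cap Z(Q)$. It follows that $C_V(a)(b-1)^2=0$. Finally, $V(a-1)^{p-1}\le C_V(a)$.

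\smallskip\noindent\emph{Step 3: every orbit of $Q$ on $\Delta$ has length at most $p^2$.}
In cases (b) and (c) we have $C_R(V)\le X$ by Lemma~\ref{lem:large}(i), so $Q^\Delta$ is elementary abelian. Suppose that it has an orbit of length at least $p^3$. Some generic $a$ acts nontrivially on this orbit, and so has at least $p^2$ cycles there. Some $b\in Q$ permutes these cycles nontrivially. Now Step 2 contradicts Lemma~\ref{lem:large}(ii).

In case (a), $V$ is the permutation module for the action of $R$ on $\{\Delta_1,\dots,\Delta_k\}$. Suppose that $Q$ has an orbit of length at least $p^2$ on this set. Then we may choose a generic $a$, and $b\in Q$, such that $\langle a,b\rangle$ has an orbit of length $p^2$. This again contradicts Step 2. So these orbits have length at most $p$, and the claim follows.

\smallskip\noindent\emph{Step 4: conclusion.}
Choose $A\le X\cap S$ of order $\mu$ and $g\in P$ with $A^g\le S$ and $A^g\not\le X$. Then $A$ normalises the Sylow subgroups $T/Q$ and $T^{g^{-1}}/Q$ of $L/Q\cong\SL_2(q)^r$. Let $L_1$ be the product of the factors in which these two differ, and let $T_1$ and $T_2$ be their intersections with $L_1$.

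For $j=1,2$, the group $C_{T_j}(A)$ projects nontrivially to every factor of $L_1$. Distinct Sylow $p$-subgroups of $\SL_2(q)$ intersect trivially, so $T_j$ is the only Sylow subgroup of $L_1$ that contains $C_{T_j}(A)$. Hence $C_{T_j}(A)$ is a Sylow subgroup of $C_{L_1}(A)$, and $T_1$ and $T_2$ are conjugate under $C_{L_1}(A)$.

So there exists $c\in L$ with $[A,c]\le Q$ and $g^{-1}c\in N_P(T)$. Then $A^c\le AQ\le S$. Since $N_P(T)$ is inactive and $A^g\not\le X$, we have $A^c\not\le X$. So $A^c$ induces a nontrivial subgroup of $Q^\Delta$, and Step 3 completes the proof.
\end{proof}

\subsection{The case $S=R$ and $[X,K]\ne1$}\label{subsec:B}

Let an element $h$ with $h^{p-1}=1$ act on a $p$-group $F$. Each $h$-composition factor of $F$ has order $p$, and $h$ acts on it as $\lambda^w$ for some $w$ modulo $30$. We call these $w$ the \emph{weights} of $F$. A \emph{weight element} of weight $w$ is an element $a\ne1$ such that $a^h=a^j$ for some $j\equiv\lambda^w\pmod p$.

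A minimal $h$-invariant subgroup covering a given composition factor is cyclic, by Maschke's theorem. So every weight is the weight of a weight element, and $[F,h]$ is generated by weight elements of nonzero weight.

\begin{prop}\label{prop:B}
If $[X,K]\ne1$, then $S\ne R$.
\end{prop}

\begin{proof}
Suppose that $S=R$. By Lemma~\ref{lem:functors}, the groups $Z(J(R))$ and $\Theta(R)$ are nontrivial normal subgroups of $N$ contained in $X$. As $H$ is reduced, neither is normal in $P$. So Lemma~\ref{lem:rankone} applies, by Theorem~\ref{thm:ZJ}. Let $C$ be a critical subgroup of $E$. By Lemma~\ref{lem:theta}, there exists $x\in R\setminus E$ with $[C,x,x,x]=1$. We shall show that $R\cap L\le X$, contradicting Lemma~\ref{lem:basic}(ii).

\smallskip\noindent\emph{Step 1: the structure of $P$.}
Let $R\le P_1\le P$ with $P_1$ being $p$-soluble, and let $C_1$ be a critical subgroup of a normal $p$-subgroup of $P_1$ that contains $E$. The elements of $P_1$ that centralise all chief factors in $C_1$ form a normal $p$-subgroup. So, by Theorem~\ref{thm:HH},
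\begin{equation}\label{eq:soluble}
\text{if $y\in R$ and $[C_1,y,y,y]=1$, then $y\in O_p(P_1)$.}
\end{equation}
Taking $P_1=P^\circ R$ and $C_1=C$, we see that $x$ centralises $P^\circ/E$. Hence so does $L$, by Lemma~\ref{lem:basic}(i). Write $\tilde P=P/E$. The same lemma shows that $L$ is perfect and that $\tilde x$ acts nontrivially on $\tilde L$. So $\tilde L$ is a central product of groups $\tilde L_1,\dots,\tilde L_r$, each of which is a quotient of $\SL_2(q)$ or $\SU_3(q)$.

Let $T=(R\cap L)E$, let $\tilde T_i=\tilde T\cap\tilde L_i$, and let $E_1=O_p(N_P(T))$. The group $N_P(T)$ is $p$-soluble, so \eqref{eq:soluble} and Lemma~\ref{lem:theta} give $\Theta(R)=\Theta(E_1)$. In particular, $N_P(T)$ normalises $\Theta(R)$.

\smallskip\noindent\emph{Step 2: an element with few weights on $C$.}
We claim that there exists $g\in\tilde L$ such that $y=[g,\tilde x]$ is a nontrivial element of $Z(\tilde T)$ commuting with $\tilde x$. If $\tilde x$ does not centralise $Z(\tilde T)$, then we can take $g\in Z(\tilde T)$. Otherwise $\tilde x$ normalises each $\tilde L_i$ and involves no field automorphism, so it acts on $\tilde L_i$ as an element $x_i\in\tilde T_i$. Choose $i$ with $x_i\ne1$. Take $g\in\tilde T_i$ if $x_i\notin Z(\tilde T_i)$, and take $g$ in a torus normalising $\tilde T_i$ otherwise. This proves the claim.

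By \eqref{eq:deg}, $d(y,U)\le5$ for every chief factor $U$ of $P$ in $C$. We may assume that the component $y_1$ of $y$ in $\tilde T_1$ is nontrivial. Over $\overline{\F}_p$, each $\tilde L$-composition factor of $U$ is a tensor product of modules for the $\tilde L_i$, so $(y_1-1)^5$ also annihilates it.

The root element $y_1$ lies in a subgroup $\Sigma_1$ of $\tilde L_1$ that is an image of $\SL_2(p)$, and whose diagonal subgroup normalises $\tilde T_1$. The element $y_1$ has a single Jordan block on each irreducible $\Sigma_1$-module. So all $\Sigma_1$-composition factors in $C$ have dimension at most $5$. Let $h$ be a $p'$-element of $N_L(T)$ that maps to $\mathrm{diag}(\lambda,\lambda^{-1})\in\Sigma_1$. Then $h^{p-1}=1$, and the weights of $C$ lie in $[-4,4]$. Moreover $[\tilde T,h]=\tilde T_1$, and the weights of $\tilde T$ lie in $[-2,2]$.

\smallskip\noindent\emph{Step 3: the weights of $E_1$ lie in $[-8,8]$.}
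Since $[E_1,h]\le T$, it suffices to consider a weight element $a\in E\setminus C$, of weight $w$ say. The map $c\mapsto[c,a]$ is a homomorphism from $C$ onto a nontrivial subgroup $F$ of $Z(C)$. The induced map onto $F/[F,a]\Phi(F)$ raises weights by $w$. So $w$ is a difference of two weights of $C$, as required.

\smallskip\noindent\emph{Step 4: $[T,h]\le X$.}
By Lemma~\ref{lem:functors}, we may apply Lemma~\ref{lem:section} to $\Theta(R)\unlhd N_H(\Theta(R))$. We obtain a section $U$ of $E_1$ that is invariant under both $N$ and $h$, and on which $K$ acts nontrivially. Let $a\in T$ be a weight element of weight $w\ne0$, so that $|w|\le8$. Multiplication by $a-1$ maps each quotient $U(a-1)^i/U(a-1)^{i+1}$ onto the next, and raises weights by $w$. So the weights of $U$ include a progression with difference $w$ and $d(a,U)$ terms.

These weights lie in $[-8,8]$, and the other $13$ residues modulo $30$ form a gap that a step of size $|w|$ cannot cross. Hence $d(a,U)\le17$, and $a\in X$ by Lemma~\ref{lem:large}(i).

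\smallskip\noindent\emph{Step 5: conclusion.}
Conjugating by $R$, we obtain for each $i$ a subgroup $\Sigma_i\le\tilde L_i$ and an element $h_i$ with the same properties. In particular, $(X\cap L)E=T$. The Schur multiplier of $\tilde L$ has order prime to $p$, so $F:=L\cap E$ satisfies $F=[F,L]$. It remains to show that $F\le X$.

Suppose not, and consider the $\tilde L$-module $M=F/\Phi(F)[F,E]$. There is a nonzero linear form $f$ on $M$ that vanishes on the image of $X\cap F$. It is fixed by $\tilde T$ and by each $h_i$, and hence by a Borel subgroup of $\Sigma_i$. So the $\Sigma_i$-module generated by $f$ is a quotient of the permutation module on the projective line over $\F_p$. This permutation module is the direct sum of the trivial module and the Steinberg module. The latter has weight $10$, so does not occur, by Step 3.

Thus $f$ is fixed by $\langle\Sigma_i,\tilde T_i\rangle=\tilde L_i$ for all $i$. This contradicts $M=[M,\tilde L]$.
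\end{proof}

\subsection{The case $S=R$ and $[X,K]=1$}\label{subsec:C}

In this subsection $P$ is once more the subgroup of $H$ that we first chose, and we use the notation of Lemma~\ref{lem:central}.

By Lemma~\ref{lem:central}(iii), $R$ is a Sylow subgroup of $C_H(D_1)$, and $N_H(D_1)=C_H(D_1)\langle\tau_1\rangle$. The transfer from $C_H(D_1)$ to $R/C_R(\tau_1)\cong D_1$ is nontrivial on $D_1$ and commutes with $\tau_1$. A suitable power of it is therefore an $N_H(D_1)$-equivariant homomorphism $C_H(D_1)\to D_1$ that is the identity on $D_1$ and kills $C_R(\tau_1)$.

By conjugation, we obtain a canonical homomorphism $\chi_D\colon C_H(D)\to D$ for every conjugate $D$ of $D_1$. Equivariance under $\tau_i$ shows that $\chi_{D_i}$ kills $X$ and all $D_j$ with $j\ne i$. If $F$ is a $p$-group with $D\le F\le C_H(D)$, and $\nu\in\F_p^*$, then Sylow's theorem in $C_H(D)$ shows that some element of $N_H(D)$ acts on $F$ as
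\begin{equation}\label{eq:reflection}
x\longmapsto x\,\chi_D(x)^{\nu-1}.
\end{equation}

\begin{lemma}\label{lem:basis}
Let $V$ be an elementary abelian normal subgroup of $R$ containing $B$, and let $\mathcal D$ be the set of $N_H(V)$-conjugates of $D_1,\dots,D_k$. Then $\chi_D(D')=1$ for all distinct $D,D'\in\mathcal D$.
\end{lemma}

\begin{proof}
Write $V$ additively, and let $\Gamma$ be the group that $N_H(V)$ induces on $V$. Represent $D\in\mathcal D$ by a pair $(\sigma,f)$, where $D=\langle\sigma\rangle$ and $\chi_D(v)=f(v)\sigma$. The pair is unique up to rescaling. By \eqref{eq:reflection}, $\Gamma$ contains the maps $v\mapsto v+(\nu-1)f(v)\sigma$.

Let $(\sigma_1,f_1)$ and $(\sigma_2,f_2)$ represent distinct members of $\mathcal D$. The map associated with the first pair sends the second to
\[(\sigma_2',f_2')=\bigl(\sigma_2+(\nu-1)f_1(\sigma_2)\sigma_1,\ \ f_2+(\nu^{-1}-1)f_2(\sigma_1)f_1\bigr).\]
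Since $\sigma_2'$ determines $f_2'$, we see that $f_1(\sigma_2)=0$ implies $f_2(\sigma_1)=0$. Let $\alpha=f_1(\sigma_2)f_2(\sigma_1)$, and suppose that $\alpha\ne0$. Then
\[f_2(\sigma_2')=1+(\nu-1)\alpha,\qquad f_2'(\sigma_2)=1+(\nu^{-1}-1)\alpha.\]
If $\alpha\ne1$, then the first expression vanishes for $\nu=1-1/\alpha$. So the second does too, which gives $\nu=-1$ and $\alpha=1/2$. Thus the invariant $\alpha$ of any two members of $\mathcal D$ is $0$, $1/2$ or $1$. If $\alpha=1/2$, then the invariant of $\langle\sigma_2\rangle$ and $\langle\sigma_2'\rangle$ is $(1+\nu)(1+\nu^{-1})/4$, and this takes more than three values. Hence $\alpha=1$.

Rescale so that $f_1(\sigma_2)=f_2(\sigma_1)=1$, and put $z=\sigma_2-\sigma_1$ and $\delta=f_2-f_1$. Rescaling $(\sigma_2',f_2')$ shows that $(\sigma_1+sz,\,f_1+\delta/s)$ represents a member of $\mathcal D$ for each $s\ne0$. By symmetry, so does $(\sigma_1+sz,\,f_2-\delta/(1-s))$ for each $s\ne1$. Therefore $(1-s+s^2)\delta=0$ for all $s\ne0,1$, and so $\delta=0$.

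We have shown that $\chi_D(D')\ne1$ if and only if $\chi_D$ and $\chi_{D'}$ have the same kernel in $V$. It follows that $z$ lies in the intersection $V_1$ of all these kernels. The quotient of two of our maps, for $\sigma_1$ and $\sigma_2$ with the same $\nu\ne1$, is the transvection $v\mapsto v+(1-\nu^{-1})f_1(v)z$. It centralises $V_1$ and $V/V_1$, so lies in $O_p(\Gamma)$, and so is induced by an element of $R$.

After conjugating, we may assume that $\langle\sigma_1\rangle=D_i$ for some $i$. The transvection then maps $D_i$ to some $D_j$ with $j\ne i$ and $\chi_{D_i}(D_j)\ne1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:C}
Suppose that $S=R$ and $[X,K]=1$. Let $U$ be an $H$-module on which $K$ acts nontrivially. Then $d(x,U)>8$ for every nontrivial $x\in R$.
\end{prop}

\begin{proof}
Let $W$ be generated by the elements $x\in R$ with $d(x,U)\le8$, and suppose that $W\ne1$. By Lemma~\ref{lem:large}(i), $W$ lies in $X$, and so is normal in $N$. If $W\le E$ then $W\unlhd P$, which is impossible as $H$ is reduced. So there exists $x\in R\setminus E$ with $d(x,U)\le8$.

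We claim that $B\le E$. For $g\in P$, the group $(B\cap E)^g$ is abelian and normal in $E$, so its elements $y$ satisfy $d(y,B)\le3$. As $B$ is a permutation module, they centralise $B$. So the normal closure $F$ of $B\cap E$ in $P$ centralises the normal closure $\langle B^P\rangle$, and $[E,\langle B^P\rangle]\le F$. If $B\not\le E$, then $L\le\langle B^P\rangle$ by Lemma~\ref{lem:basic}(i). Then $[E,L,L]=1$ and so $[E,L]=1$, contrary to Lemma~\ref{lem:basic}(ii).

Hence $V=\langle B^P\rangle=F$ is elementary abelian. By Lemma~\ref{lem:basis}, it is the direct product of the members of $\mathcal D$.

Let $y$ be a $p$-element that centralises some $D\in\mathcal D$, with $\chi_D(y)\ne1$. By \eqref{eq:reflection}, a generator of $D$ is the quotient of two commuting conjugates of $y$. So $d(y,U)\ge16$, by \eqref{eq:deg} and Lemma~\ref{lem:large}(i). In particular, this bound holds for all nontrivial $y\in V$.

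If $x$ did not centralise $V$, then some nontrivial commutator $y=[v,x]\in V$ would commute with $x$, and \eqref{eq:deg} would give $d(y,U)\le15$. So $x$ centralises $V$, and then $\chi_D(x)=1$ for all $D\in\mathcal D$. Thus $x$ lies in the normal subgroup $P_0=P\cap\bigcap_{D\in\mathcal D}\ker\chi_D$ of $P$, and so $L\le P_0$ by Lemma~\ref{lem:basic}(i). However, $R\cap P_0\le C_R(B)=X\times B$, and hence $R\cap P_0\le X$. This contradicts Lemma~\ref{lem:basic}(ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{subsec:end}

We no longer assume that $H$ is reduced.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By hypothesis $[X,K]\ne1$, the group $H$ is active, and $N_H(J(R))$ is inactive. Let $Y$ be maximal among the normal subgroups of $N$ that lie in $X$ and have active normaliser; we allow $Y=1$. Let $\bar H=N_H(Y)/Y$.

If an element of $N_H(Y)$ shows that $A$ is mobile, then it shows that $AY$ is mobile. So the largest order of a mobile subgroup for $\bar H$, $\bar N$ and $\bar X$ is $\mu/|Y|$. By the choice of $Y$, the group $\bar H$ is reduced. Choose $S$ and $P$ for $\bar H$ as above. If $S\ne\bar R$, then the result follows from Proposition~\ref{prop:A} on taking preimages.

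Suppose that $S=\bar R$. Then $[\bar X,\bar K]=1$ by Proposition~\ref{prop:B}. Since $K$ is perfect and $[X,K]\ne1$, it follows that $[Y,K]\ne1$. Apply Lemma~\ref{lem:section} to $Y\unlhd N_H(Y)$, and let $U=V/V_0$. This is an $\bar H$-module on which $\bar K$ acts nontrivially. By Proposition~\ref{prop:C}, $d(x,U)>8$ for all $x\in R\setminus Y$, whilst $Y$ centralises $U$. So $J(R)\le Y$ by Lemma~\ref{lem:replace}.

Now $J(R)=J(Y)$ is normal in $N_H(Y)$. Hence $N_H(J(R))$ is active, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $t=2p^4$. Suppose that $G\le\Sym(\Omega)$ is $t$-transitive and is not a giant, and that its degree $n$ is least subject to this.

Choose $\Lambda_1\subset\Omega$ with $p^4-1\le|\Lambda_1|\le2p^4-2$ and $|\Lambda_1|\equiv n\pmod{p^4}$. Write $\Lambda_1$ as a disjoint union $\Lambda_0\cup\Delta_0$, where $|\Delta_0|=p^4-1$, and let $H=G_{(\Lambda_0)}$. Then $H$ is $p^4$-transitive on $\Omega\setminus\Lambda_0$, and this set has size congruent to $-1$ modulo $p^4$. So the index
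\[|H:H_{\Delta_0}|=\binom{n-|\Lambda_0|}{p^4-1}\]
is prime to $p$, and some Sylow $p$-subgroup $R$ of $H$ stabilises $\Delta_0$. It induces a Sylow subgroup of $\Sym(\Delta_0)$, so it has $p-1$ orbits on $\Delta_0$ of each of the lengths $1$, $p$, $p^2$ and $p^3$.

The group $R_0=R_{(\Delta_0)}$ is a Sylow subgroup of $G_{(\Lambda_1)}$, which is transitive on $\Omega\setminus\Lambda_1$. So all orbits of $R_0$ outside $\Lambda_1$ have length divisible by $p^4$. Hence $R_0\ne1$, and every $G$-conjugate of $R_0$ in $R$ fixes $\Delta_0$ pointwise. That is, $R_0$ is weakly closed in $R$ with respect to $G$.

Let $\mathcal W$ be the set of nontrivial subgroups of $R_0$ that are weakly closed in $R$ with respect to $G$. The next lemma is Witt's argument.

\begin{lemma}\label{lem:witt}
If $W\in\mathcal W$, then $N_G(W)$ induces a giant on $\Fix(W)$.
\end{lemma}

\begin{proof}
Let $m=\min\{t,|\Fix(W)|\}$. Let $\alpha$ and $\beta$ be $m$-tuples of distinct points of $\Fix(W)$, where $\alpha$ includes all points of $\Lambda_0$. Choose $g\in G$ with $\beta^g=\alpha$. Then $W$ and $W^g$ lie in $G_\alpha\le H$, so there exists $y\in G_\alpha$ such that $\langle W,W^{gy}\rangle$ is a $p$-group. This group is conjugate to a subgroup of $R$, so weak closure gives $W^{gy}=W$. Thus $N_G(W)$ is $m$-transitive on $\Fix(W)$. The result is now clear if $m<t$, and otherwise follows from the minimality of $n$.
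\end{proof}

Choose $W\in\mathcal W$ with $\Fix(W)$ maximal, and put
\[\Delta=\Fix(W)\setminus\Lambda_0,\qquad X=R_{(\Delta)},\qquad N=N_{H_\Delta}(X).\]
Then $R\le N_H(W)\le H_\Delta$, and $X\ge W$ is a nontrivial Sylow subgroup of $H_{(\Delta)}$. By Lemma~\ref{lem:witt} and the Frattini argument, $N$ induces a giant on $\Delta$. The set $\Delta\setminus\Delta_0$ is a union of $R_0$-orbits, so $|\Delta|\equiv-1\pmod{p^4}$. Thus Hypothesis~\ref{hyp} holds. The following lemma is where high transitivity meets fusion.

\begin{lemma}\label{lem:short}
Every subgroup $A$ of $X$ with a nontrivial orbit on $\Omega$ of length at most $p^3$ is mobile.
\end{lemma}

\begin{proof}
Some element of $H$ maps the orbit to an $R$-orbit $\Pi\subseteq\Delta_0$ of the same length. The corresponding conjugate of $A$ lies in $H_\Pi$, which has $R$ as a Sylow subgroup. So some conjugate of $A$ lies in $R$ and is transitive on $\Pi$.
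\end{proof}

\begin{prop}\label{prop:centralises}
The group $K$ centralises $X$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:functors}, $J(R)\le X$. Since $J(R)$ is weakly closed in $R$, it lies in $\mathcal W$, so $\Fix(J(R))=\Fix(W)$ by the choice of $W$. Hence $N_H(J(R))\le H_\Delta$, and $X$ is strongly closed in $R$ with respect to $N_H(J(R))$. On the other hand, subgroups of $X$ of order $p$ are mobile, by Lemma~\ref{lem:short}.

Theorem~\ref{thm:local} now provides a mobile subgroup $A$ of largest order that has a nontrivial orbit on $\Omega$ of length at most $p^2$. The group $X$ itself is not mobile: if $h\in H$ and $X^h\le R$, then $h$ normalises $J(R)$, and so $X^h=X$. Therefore $A$ has index $p$ in some subgroup $A_1$ of $X$. This group has a nontrivial orbit of length at most $p^3$, so it is mobile by Lemma~\ref{lem:short}. This contradicts the choice of $A$.
\end{proof}

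\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:centralises}, we may use the notation of Lemma~\ref{lem:central}. Let $D_1=\langle\sigma\rangle$, let $\tau=\tau_1$, and let $\Gamma=H_{(\Delta_1)}D_1$. Then $\tau$ normalises $\Gamma$, and $R$ is a Sylow subgroup of $\Gamma$ with $\sigma\in Z(R)$. We claim that $\sigma$ is the only $\Gamma$-conjugate of $\sigma$ in $R$.

By Theorem~\ref{thm:alperin}, it suffices to show that $N_\Gamma(E)$ centralises $\sigma$ whenever $E\le R$ is centric in $\Gamma$ and $N_R(E)$ is a Sylow subgroup of $N_\Gamma(E)$. Such a group has the form $E=D_1\times F$, where $F=E_{(\Delta_1)}$ is centralised by $\tau$. Let $g\in N_\Gamma(E)$. Then $g$ normalises $F$ and centralises $E/F$, so the element $[g,\tau]\in N_\Gamma(E)$ centralises both $F$ and $E/F$.

The automorphisms with this property form a normal $p$-subgroup of $N_\Gamma(E)/C_\Gamma(E)$. They are therefore induced by $N_R(E)$, so they fix $\sigma$, and so are trivial. Thus $g$ and $\tau$ induce commuting automorphisms of $E$. Hence $g$ normalises $[E,\tau]=D_1$, and so centralises $\sigma$. This proves the claim.

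Suppose that $\sigma$ has a cycle of length $p$ on $\Omega$ other than $\Delta_1$. Some element of $H_{(\Delta_1)}$ maps it to an $R$-orbit $\Pi\subseteq\Delta\setminus\Delta_1$ of length $p$. By Sylow's theorem in $\Gamma_\Pi$, some $\Gamma$-conjugate of $\sigma$ lies in $R$ and moves the points of $\Pi$. This contradicts the claim, since $\sigma$ fixes $\Delta\setminus\Delta_1$ pointwise.

So $\sigma$ is a $p$-cycle on $\Omega$. A primitive group of degree $n\ge p+3$ that contains a $p$-cycle is a giant, by a theorem of Jordan \cite[Theorem 3.3E]{DM}. This final contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Livingstone and Wagner \cite{LW} proved that if $5\le t\le n/2$, then a group that is transitive on $t$-subsets is $t$-transitive. So the first assertion follows from Theorem~\ref{thm:main}. A maximal subgroup $G\ne\Alt(n)$ therefore has an orbit on $t$-subsets that $\Sym(n)$ does not preserve. The automorphism group of this hypergraph contains $G$, and so equals $G$.
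\end{proof}

Our argument avoids Schreier's conjecture, but does not prove any case of it. We end by asking whether the same methods can reach a weak form of it.

\begin{question}
Can one prove, without CFSG, that there is a constant $k$ such that $\Alt(k)$ is not a section of the outer automorphism group of any finite simple group?
\end{question}

\end{document}
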